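\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{hypO}{Hypothesis (O)}
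\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title[From the Tate conjecture to the Hodge conjecture]{From the Tate conjecture to the Hodge conjecture\\ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Tate conjecture implies the Hodge conjecture for all smooth projective varieties over $\Qbar$, granting one hypothesis: the linear case of the Galois invariance of period relations announced in December 2026. From the same hypothesis, and without the Tate conjecture, we deduce the Mumford--Tate conjecture for non-CM newforms of every weight $\geq 2$. We also deduce that the Hodge locus of a family over a curve has finitely many algebraic points of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d\geq1$ over a number field $k\subset\Qbar\subset\C$, and fix a prime $\ell$. The cohomology $H=\bigoplus_i H^i(X(\C),\Q)$ carries a Hodge structure, and $H_\ell=H\otimes\Q_\ell$ carries a Galois representation
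\[
\rho_\ell\colon \Gal(\Qbar/k)\longrightarrow \GL(H_\ell).
\]
A \emph{Hodge class} is an element of $H^{2p}$ of type $(p,p)$. A \emph{Tate class} is an element of $H^{2p}_\ell$ on which an open subgroup of the Galois group acts by the $(-p)$-th power of the cyclotomic character. The Hodge and Tate conjectures predict that algebraic cycles span these classes, over $\Q$ and over $\Q_\ell$ respectively.

It is a long-standing question whether the second conjecture implies the first. The obstacle is that the definition of a Hodge class gives no information about its Galois conjugates. Let $G_\ell$ be the Zariski closure of the image of $\rho_\ell$, and let $\MT$ be the Mumford--Tate group of $H$. The missing statement has two equivalent forms:
\begin{itemize}
\item every Hodge class on a power of $X$ is a Tate class;
\item $G_\ell^0\subseteq\MT_{\Q_\ell}$, which is one inclusion of the \emph{Mumford--Tate conjecture} $G_\ell^0=\MT_{\Q_\ell}$.
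\end{itemize}

For abelian varieties this is due to Piatetski-Shapiro \cite{PS} and Deligne \cite{Del82}, and a proof of the whole Mumford--Tate conjecture has recently been announced \cite{OAIMT}. Other known cases use a link with abelian varieties, as for hyperk\"ahler varieties \cite{And96} and varieties with $h^{2,0}=1$ that vary in suitable families \cite{Moo}. Results on fields of definition of Hodge loci \cite{Voi,KOU} need the class to deform. In this paper we treat arbitrary varieties over $\Qbar$ and use no deformation. Instead, we control the Galois action on Hodge classes through the vanishing of periods.

\subsection*{Main result}
We first state the one input that we assume.

\begin{definition}
For an algebraic de Rham class $\omega\in H^i_{\dR}(X_{\Qbar})$, set
\[
\Ann(\omega)=\Big\{\gamma\in H_i(X(\C),\Q)\ :\ \int_\gamma\omega=0\Big\}.
\]
\end{definition}

\begin{hypO}
For every smooth projective $X$ over a number field, every $i$ and every $\omega\in H^i_{\dR}(X_{\Qbar})$, the subspace $\Ann(\omega)\otimes\Q_\ell$ of $\ell$-adic homology is stable under $G_\ell^0$.
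\end{hypO}

We need this for a single prime $\ell$. For $i=1$ it follows from W\"ustholz's analytic subgroup theorem \cite{Wus}. In general it is the linear case of the period-orbit theorem announced, for $\ell=2$, in \cite[Theorem 7.3]{OAI}. It also follows from Grothendieck's period conjecture. Section~\ref{sec:orbit} explains both points.

\begin{remark}\label{rem:status}
The preprint \cite{OAI} is unpublished. We know it only through the accounts in \cite{Ising,Wang}, and we have not checked its proof. \emph{Our three theorems are therefore conditional on} (O). They become unconditional, with $\ell=2$, if the announcement is correct as we read it in Section~\ref{sec:orbit}. Everything else that we use is published.
\end{remark}

\begin{theorem}\label{thm:main}
Assume \textup{(O)}. Let $X$ be a smooth projective variety of dimension $d$ over $\Qbar$. Suppose that every class in $H^{2d}((X\times X)(\C),\Q)$ that is both a Hodge class and a Tate class is algebraic. Then the Hodge conjecture holds for $X$ in every codimension.

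In particular, the Tate conjecture for $X\times X$ implies the Hodge conjecture for $X$.
\end{theorem}

\begin{proof}
Let $B\subseteq H^{2p}$ be the space of Hodge classes. It is an isotypic component of the semisimple Hodge structure $H$. It is therefore the image of a central idempotent $e$ of the algebra of Hodge endomorphisms of $H$. By the K\"unneth formula and Poincar\'e duality, $e$ is a Hodge class in $H^{2d}((X\times X)(\C),\Q)$.

We apply the assumption first to $e$, and only afterwards to the elements of $B$. By Theorem~\ref{thm:normal} below, $e$ commutes with $G_\ell^0$. So $e$ is also a Tate class, and hence is algebraic. Proposition~\ref{prop:frob} now shows that $B$ consists of Tate classes.

Let $t\in B$ and let $\eta$ be an ample class. The class $t\times\eta^{d-p}$ on $X\times X$ has degree $2d$ and is both Hodge and Tate, so it is algebraic. Multiplying by $1\times\eta^p$ and pushing forward to the first factor gives a nonzero multiple of $t$. Thus $t$ is algebraic.

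For the last assertion, a rational class lying in the $\Q_\ell$-span of the algebraic classes lies in their $\Q$-span.
\end{proof}

The structural statement used in this proof is the following. Write $\Hg\subseteq\MT$ for the Hodge group and $E$ for the algebra of Hodge endomorphisms of $H$.

\begin{theorem}\label{thm:normal}
Assume \textup{(O)}. Then $G_\ell^0$ normalizes $\Hg_{\Q_\ell}$ and commutes with the centre of $E$. Moreover,
\[
\Lie G_\ell\ \subseteq\ (\Lie\Hg+E)\otimes\Q_\ell .
\]
\end{theorem}

\begin{remark}
That a period conjecture should constrain Hodge classes is an old idea; see \cite[Chapters 7 and 23]{And04}. The passage from a stable space of invariant tensors to a normality statement follows Andr\'e's argument for monodromy groups \cite{And92}. The applications of \cite{OAI} that we have seen concern transcendence, but we cannot exclude that the first step, Proposition~\ref{prop:stable}, is also observed there.
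\end{remark}

\begin{remark}
We do not treat complex varieties with no model over $\Qbar$. Voisin \cite{Voi} reduces that case to ours for classes whose Hodge locus is defined over $\Qbar$.
\end{remark}

\subsection*{Applications}
Theorem~\ref{thm:normal} turns open image theorems into computations of Mumford--Tate groups. No conjecture on algebraic cycles is needed for this.

\begin{theorem}\label{thm:appl}
Assume \textup{(O)} for one prime.
\begin{enumerate}
\item The Mumford--Tate conjecture holds, at every prime, for the motive of any newform of weight $\geq2$ without complex multiplication.
\item Let $\mathcal X\to S$ be a smooth projective family over a smooth geometrically connected curve over $k$, and let $\delta\geq1$. Only finitely many $s\in S(\Qbar)$ with $[k(s):k]\leq\delta$ have a Mumford--Tate group smaller than the generic one.
\end{enumerate}
\end{theorem}

Part (1) is classical in weight $2$, where the motive is that of an abelian variety. For abelian schemes, part (2) follows from \cite{CT} and \cite{Del82}. For general families, the closest result we know is the unconditional theorem of Baldi, Binyamini and Urbanik \cite{BBU} that algebraic Hodge generic points are dense.

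\subsection*{Notation}
Varieties are geometrically connected, and we enlarge $k$ whenever convenient.
\begin{itemize}
\item A \emph{system} on $X$ is a graded sub-Hodge structure $V\subseteq H$ such that $V_\ell=V\otimes\Q_\ell$ is stable under $G_\ell^0$.
\item $\Hg(V)$ is the smallest $\Q$-subgroup of $\GL(V)$ whose real points contain the circle acting by $z^{p-q}$ on $V^{p,q}$. It is connected and reductive. Its Lie algebra is $\h(V)$.
\item $\g(V)$ is the image of $\Lie G_\ell$ in $\End(V_\ell)$, and $E(V)$ is the algebra of Hodge endomorphisms of $V$.
\item $w$ is multiplication by $i$ in degree $i$, so that $\Lie\MT(V)=\h(V)+\Q w$.
\item $\eta$ is an ample class on $X$. An element $x\in\g(H)$ acts on $\eta$ by a scalar $c(x)$. Thus $t\in H_\ell^{2p}$ is a Tate class exactly when $xt=p\,c(x)\,t$ for all $x\in\g(H)$.
\item $Q$ is the polarization of $H^i$ obtained from $\eta$ and the Lefschetz decomposition. It is Galois equivariant with values in $\Q_\ell(-i)$, so
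\begin{equation}\label{eq:pol}
Q(xu,v)+Q(u,xv)=i\,c(x)\,Q(u,v)\qquad (x\in\g(H)).
\end{equation}
\end{itemize}

\section{Linearizing the period-orbit statement}\label{sec:orbit}

Regard the period matrix of $H^i$ as the comparison isomorphism
\[
\Pi\colon H^i_{\dR}(X_{\Qbar})\otimes\C\longrightarrow H^i\otimes\C,
\]
written in a $\Qbar$-basis of de Rham cohomology and a $\Q$-basis of $H^i$. By the \emph{period-orbit statement} we mean the following assertion, which is how we read \cite[Theorem 7.3]{OAI} in this case.
\begin{quote}
If a polynomial with coefficients in $\Qbar$ vanishes at $\Pi$, then it vanishes at $\iota(g)\Pi$ for every $g\in G_\ell^0(\Q_\ell)$ and every field embedding $\iota\colon\Q_\ell\to\C$.
\end{quote}
Grothendieck's period conjecture \cite[\S7.5]{And04} implies this. It makes the $\Qbar$-Zariski closure of $\Pi$ a torsor under the motivic Galois group, and that group contains $G_\ell^0$ after extension of scalars.

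\begin{lemma}
The period-orbit statement, for linear polynomials only, implies \textup{(O)}.
\end{lemma}

\begin{proof}
Let $\gamma\in\Ann(\omega)$ and $g\in G_\ell^0(\Q_\ell)$. Write $g\gamma=\sum_{j=1}^r a_j\gamma_j$, with rational cycles $\gamma_j$ and with $a_1,\dots,a_r\in\Q_\ell$ linearly independent over $\Q$. Apply the statement to $g^{-1}$ and to the linear relation $\int_\gamma\omega=0$. This gives
\[
\sum_j\iota(a_j)\int_{\gamma_j}\omega=0\qquad\text{for every }\iota.
\]
The span of the vectors $(\iota(a_j))_j\in\C^r$ is stable under $\operatorname{Aut}(\C)$, so it is defined over $\Q$. It lies in no rational hyperplane, so it is all of $\C^r$. Hence every $\gamma_j$ belongs to $\Ann(\omega)$.
\end{proof}

\section{Locating the monodromy group}\label{sec:normal}

In this section we assume (O).

\begin{proposition}\label{prop:stable}
The $\Q_\ell$-span of the Hodge classes in $H^{2p}$ is stable under $G_\ell^0$.
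\end{proposition}

\begin{proof}
A rational class is of type $(p,p)$ exactly when it lies in $F^p(H^{2p}\otimes\C)$. Under the cup product, this subspace is the orthogonal of $F^{d-p+1}(H^{2d-2p}\otimes\C)$. The Hodge filtration is defined on algebraic de Rham cohomology, so the latter space has a basis $\omega_1,\dots,\omega_m$ in $H^{2d-2p}_{\dR}(X_{\Qbar})$.

Poincar\'e duality $H^{2p}\simeq H_{2d-2p}(X(\C),\Q)$ therefore identifies the Hodge classes with $\bigcap_j\Ann(\omega_j)$. On $\ell$-adic realizations this duality is Galois equivariant up to a power of the cyclotomic character, so it preserves the stability of subspaces. The claim follows from (O).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Let $B_n$ be the space of $\Hg$-invariants in $H^{\otimes n}=H^\bullet(X^n(\C),\Q)$. It is the sum, over all degrees, of the spaces of Hodge classes on $X^n$. By Proposition~\ref{prop:stable} applied to $X^n$, the group $G_\ell^0$ preserves $B_n\otimes\Q_\ell$.

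A reductive group is the pointwise stabilizer of its invariants in the spaces $H^{\otimes a}\otimes(H^\vee)^{\otimes b}$ \cite[Proposition 3.1]{Del82}. The class of the diagonal lies in $B_2$ and identifies $H^\vee$ with $H$. It follows that $\Hg$ is the pointwise stabilizer of the spaces $B_n$. Hence $G_\ell^0$ normalizes $\Hg_{\Q_\ell}$.

Being connected, $G_\ell^0$ acts trivially on the central torus of $\Hg_{\Q_\ell}$, by rigidity of tori. Derivations of a semisimple Lie algebra are inner. So for each $x\in\g(H)$ there is $y\in\h(H)\otimes\Q_\ell$ such that $x-y$ commutes with $\h(H)$. The operator $x-y$ also preserves degrees, so it lies in $E\otimes\Q_\ell$. This proves the inclusion of Lie algebras. Finally, the centre of $E$ commutes with both $\h(H)$ and $E$, hence with $\g(H)$ and with $G_\ell^0$.
\end{proof}

\begin{corollary}\label{cor:system}
Let $V$ be a system. Then $\g(V)$ normalizes $\h(V)\otimes\Q_\ell$, is contained in $(\h(V)+E(V))\otimes\Q_\ell$, and commutes with the centre of $E(V)$.
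\end{corollary}

\begin{proof}
The algebras $\g(V)$ and $\h(V)$ are the images of $\g(H)$ and $\h(H)$. In the preceding proof $x$ and $y$ both preserve $V_\ell$, so $x-y$ restricts to an element of $E(V)\otimes\Q_\ell$. The last claim follows as before.
\end{proof}

\section{Computing the Galois action on Hodge classes}\label{sec:frob}

Proposition~\ref{prop:stable} gives a Galois action on the span of the Hodge classes. It does not show that this action has finite image after the Tate twist. For that we must compare with crystalline cohomology, which is why we need an algebraic projector.

The next proposition does not use (O). Arguments of this kind are known, compare Kisin and Wortmann \cite{KW}, and we give the proof of the form that we need.

\begin{proposition}\label{prop:frob}
Let $e$ be an algebraic cycle of codimension $d$ on $X\times X$, with rational coefficients and defined over $k$. Suppose that $e$ acts on $H$ as a projector onto a subspace $U\subseteq H^i$, and that $U\otimes\C\subseteq F^m$ for some $m\geq0$.
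\begin{enumerate}
\item For almost all places $v$ of $k$, the operator $q_v^{-m}\mathrm{Fr}_v$ on $U_\ell$ has characteristic polynomial in $\Z[T]$. Here $\mathrm{Fr}_v$ is the geometric Frobenius and $q_v$ is the norm of $v$.
\item If $i=2m$, then $U$ consists of Tate classes.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Spread out $X$ and $e$ over $\mathcal O_k[1/N]$, with $X$ smooth and projective. Take $N$ divisible by $\ell$, by $m!$ and by the discriminant of $k$. Enlarge $N$ so that Hodge and de Rham cohomology are locally free, the Hodge filtration is by direct summands, and $e$ preserves de Rham cohomology.

Let $v\nmid N$, with $q_v=r^a$ and $r$ prime. Let $D$ be the $i$-th de Rham cohomology over the completion $\mathcal O_v$. It is the crystalline cohomology of the special fibre \cite{BO}, and so carries a semilinear Frobenius $\varphi$.

In both the $\ell$-adic and the crystalline cohomology of the special fibre, $e$ acts as a projector that vanishes outside degree $i$. Here we use crystalline cycle classes \cite{GM} and their compatibility with de Rham classes. By the Lefschetz trace formula, the trace of $e\circ\mathrm{Fr}_v^n$ in either theory is $(-1)^i$ times the same intersection number. Hence $\mathrm{Fr}_v$ on $U_\ell$ and $\varphi^a$ on $eD$ have the same characteristic polynomial, and it has rational coefficients.

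We have $eD\subseteq F^mD$, because this holds over $\C$ and $F^mD$ is saturated. Since $r>m$, Mazur's estimate \cite{Maz} gives $\varphi(F^mD)\subseteq r^mD$. As $\varphi$ commutes with $e$, we obtain
\[
\varphi(eD)\subseteq eD\cap r^mD=r^meD.
\]
So the characteristic polynomial of $q_v^{-m}\mathrm{Fr}_v$ on $U_\ell$ is integral at $r$. It is integral at every other prime because the eigenvalues of $\mathrm{Fr}_v$ are algebraic integers \cite{Del74}.

(2) By \cite{Del74}, the polynomials in (1) now have all their roots on the unit circle. Their degree is fixed, so they form a finite set. By Chebotarev's theorem and continuity, every Galois element acts on $U_\ell(m)$ with characteristic polynomial in this set. An open subgroup therefore acts unipotently. After enlarging $k$, Kolchin's theorem makes the image $\Gamma$ a group of upper unitriangular matrices. In particular $\Gamma$ is torsion-free.

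The Hodge--Tate decomposition is compatible with algebraic correspondences \cite{Fal}. Since $U$ has type $(m,m)$, all Hodge--Tate weights of $U_\ell(m)$ are zero, at every place above $\ell$. By Sen's theorem \cite{Sen}, inertia at these places has finite image in $\Gamma$, hence trivial image.

Suppose that $\Gamma\neq1$. An entry on the first superdiagonal that does not vanish identically gives a nonzero continuous homomorphism $\Gamma\to\Q_\ell$. It cuts out a $\Z_\ell$-extension of $k$ that is unramified above $\ell$. Any $\Z_\ell$-extension is unramified at all other places, so this contradicts the finiteness of the class number. Thus $\Gamma=1$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. The same argument reaches two related conjectures. We use the \emph{generalized Tate conjecture} for $X$ in the following form: over any finite extension of $k$, a subrepresentation of $H^i_\ell$ on which almost all $q_v^{-m}\mathrm{Fr}_v$ have integral eigenvalues is supported in codimension $m$.

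\begin{corollary}
Assume \textup{(O)}.
\begin{enumerate}
\item The Tate conjecture for $X\times X$ and the generalized Tate conjecture for $X$ imply the generalized Hodge conjecture for $X$.
\item If the Tate conjecture holds for all powers of $X$, then $G_\ell^0\subseteq\MT_{\Q_\ell}$. Equality holds if $\rho_\ell$ is also semisimple.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The largest sub-Hodge structure $U\subseteq H^i$ with $U\otimes\C\subseteq F^m$ is a sum of isotypic components. Its projector is central in $E$, so it is a Tate class by Theorem~\ref{thm:normal}, and hence is algebraic. By Proposition~\ref{prop:frob}(1) and the generalized Tate conjecture, $U_\ell$ vanishes outside a closed subset of codimension $m$. The same then holds for $U$.

(2) By Theorem~\ref{thm:main}, Hodge classes on powers of $X$ are algebraic, hence Tate. So for $x\in\g(H)$ the operator $x-\frac12c(x)w$ annihilates all the spaces $B_n$, and lies in $\h(H)\otimes\Q_\ell$. This gives the inclusion. If $\rho_\ell$ is semisimple, then $G_\ell^0$ is reductive and is the pointwise stabilizer of its invariant tensors. These are Tate classes on powers of $X$, so they are algebraic and are fixed by $\MT$.
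\end{proof}

In several cases the polarization replaces the algebraic projector, and the Tate conjecture is not needed.

\begin{proposition}\label{prop:noTate}
Assume \textup{(O)}.
\begin{enumerate}
\item Let $t$ be a Hodge class, and suppose that a nonzero complex multiple of $t$ lies in $H^{2p}_{\dR}(X_{\Qbar})$. Then $t$ is a Tate class. This applies to every class that is absolute Hodge in the de Rham sense of \cite{CS}.
\item Let $V=\bigoplus_jV_j$ be a sum of pure systems on $X$, and suppose that each $E(V_j)$ is a product of totally real fields. Then $\g(V)\subseteq\Lie\MT(V)\otimes\Q_\ell$.
\item The condition on $V_j$ in \textup{(2)} holds if $\g(V_j)$ acts absolutely irreducibly and the Hodge numbers of $V_j$ have greatest common divisor $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume $t\neq0$. If $\omega$ is the given multiple of $t$, then $\Ann(\omega)$ is the kernel of $t$ on homology. So $\g(H)$ preserves the line $\Q_\ell t$. The Hodge--Riemann relations give $Q(t,t)\neq0$, and \eqref{eq:pol} then gives $xt=p\,c(x)\,t$.

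(2) Let $x\in\g(H)$. By Corollary~\ref{cor:system}, its restriction to $V_\ell$ is $y+\epsilon$, with $y\in\h(V)\otimes\Q_\ell$ and $\epsilon\in E(V)\otimes\Q_\ell$. Both $x$ and $y$ preserve each $V_{j,\ell}$, so $\epsilon$ does too. The adjoint for $Q$ is a positive involution of $E(V_j)$, hence is the identity. Thus $\epsilon$ is self-adjoint on $V_{j,\ell}$, while $y$ is skew-adjoint. Now \eqref{eq:pol} gives $\epsilon=\frac12c(x)w$.

(3) The centre of $E(V_j)$ commutes with $\g(V_j)$, so it equals $\Q$. Hence $E(V_j)\otimes\C$ is a matrix algebra $M_n(\C)$. It acts on every $V_j^{p,q}$, so $n$ divides all the Hodge numbers. Therefore $n=1$.
\end{proof}

\section{Computing the Mumford--Tate group}\label{sec:MT}

We again assume (O). The following lemma transfers a simple factor from the Galois side to the Hodge side.

\begin{lemma}\label{lem:factor}
Let $V$ be a system, and let $\n\subseteq\End(V)$ be a Lie subalgebra that is simple over $\Q$. Suppose that $\n$ is a sub-Hodge structure of weight $0$, not entirely of type $(0,0)$, and that $\n\otimes\Q_\ell\subseteq\g(V)$. Then $\n\subseteq\h(V)$.
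\end{lemma}

\begin{proof}
The assumptions on the Hodge structure of $\n$ give $0\neq[\h(V),\n]\subseteq\n$. Corollary~\ref{cor:system} gives $[\n,\h(V)]\subseteq\h(V)$. So $\n\cap\h(V)$ is a nonzero ideal of $\n$, and it equals $\n$.
\end{proof}

\subsection{Modular forms}

\begin{proof}[Proof of Theorem~\ref{thm:appl}(1)]
Let $f$ be a newform of weight $\kappa\geq2$ without complex multiplication, with coefficient field $K_f$. Its motive gives a system $V$ on a Kuga--Sato variety \cite{Sch}. It has dimension $2$ over $K_f$, with Hodge types $(\kappa-1,0)$ and $(0,\kappa-1)$ at every embedding of $K_f$.

We use the theorem of Momose and Ribet \cite{Mom,Rib}. Let $F\subseteq K_f$ be the field fixed by the inner twists of $f$. The commutant in $\End(V)$ of the Hecke operators and the twisting operators is a quaternion algebra $D$ over $F$. For every prime $\ell'$, the Lie algebra of the $\ell'$-adic Galois image is $(\Q\oplus D^0)\otimes\Q_{\ell'}$, where $D^0$ consists of the elements of reduced trace zero.

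The Hecke and twisting operators respect the Hodge structure, so $\h(V)\subseteq D$. Since $\bigwedge^2_{K_f}V$ has type $(\kappa-1,\kappa-1)$, we have $\h(V)\subseteq D^0$. In particular $D^0$ is a sub-Hodge structure of $\End(V)$. It is simple over $\Q$. It is not of type $(0,0)$, because $\h(V)\neq0$ and $D^0$ has trivial centre.

Lemma~\ref{lem:factor}, applied at the prime for which (O) is assumed, gives $\h(V)=D^0$. Thus $\Lie\MT(V)=\Q\oplus D^0$, which matches the Galois Lie algebra at every prime.
\end{proof}

\subsection{Families}
Let $\mathcal X\to S$ be smooth and projective, with $S$ smooth over $k$ and of any dimension. Call $s\in S(\Qbar)$ \emph{Galois generic} if the image of $\Gal(\Qbar/k(s))$ on the $\ell$-adic cohomology of $\mathcal X_s$ is open in the image of the arithmetic fundamental group of $S$. Call it \emph{Hodge generic} if its Mumford--Tate group is the generic one.

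\begin{proposition}\label{prop:generic}
Every Galois generic point of $S(\Qbar)$ is Hodge generic.
\end{proposition}

\begin{proof}
Let $V$ be the cohomology of $\mathcal X_s$. Let $L\subseteq\GL(V)$ be the generic Mumford--Tate group, transported to $s$, and let $N$ be the identity component of the Zariski closure of the topological monodromy group. Then $\MT(V)\subseteq L$, and $N$ is a semisimple normal subgroup of $L$ \cite[Theorem 1]{And92}. After passing to a finite \'etale cover of $S$, we may assume that the monodromy lies in $N(\Q)$. Every representation of $L$ then defines a sum of polarizable variations of Hodge structure on $S$.

Let $\n$ be a $\Q$-simple ideal of $\Lie N$. It is a representation of $L$, so its Hodge numbers are constant on $S$. If it had type $(0,0)$, then by looking at a Hodge generic point we would find that $L$ acts trivially on it. This is absurd, since $\n$ is not abelian. As $s$ is Galois generic, $\g(V)$ contains $\n\otimes\Q_\ell$. Lemma~\ref{lem:factor} gives $\n\subseteq\h(V)$. Hence $N\subseteq\MT(V)$.

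A faithful representation of $L/N$ defines a variation with trivial monodromy. It is constant, by the theorem of the fixed part. Its Mumford--Tate group at $s$ is therefore the generic one, which means that $\MT(V)$ surjects onto $L/N$. So $\MT(V)=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:appl}(2)]
Cadoret and Tamagawa \cite[Theorem 1.1]{CT} prove the following for an $\ell$-adic representation of the fundamental group of a curve over $k$. If the Lie algebra of the geometric image is perfect, then only finitely many closed points of degree at most $\delta$ have non-open Galois image. In our case that Lie algebra is $\Lie N\otimes\Q_\ell$, which is semisimple. Proposition~\ref{prop:generic} concludes the proof.
\end{proof}

\begin{remark}
When $S$ has any dimension, the points of $S(k)$ that are not Galois generic form a thin set \cite[\S10.6]{Ser}. So, under (O), the $k$-points of the Hodge locus form a thin set.
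\end{remark}

\section{Examples}

All three examples assume (O).

\begin{example}[The discriminant form]
For the cusp form $\Delta$ of weight $12$ we have $D=M_2(\Q)$. Its Hodge structure, of types $(11,0)$ and $(0,11)$, therefore has Mumford--Tate group $\GL_2$. In particular it has no complex multiplication.
\end{example}

\begin{example}[Pencils of hypersurfaces]
Consider a Lefschetz pencil over $k$ of projective hypersurfaces of odd dimension $n$, with $H^n\neq0$. Its monodromy is Zariski dense in the symplectic group \cite[5.10]{Del74}. By Theorem~\ref{thm:appl}(2), all but finitely many members $X_s$ with $[k(s):k]\leq\delta$ have Hodge group $\operatorname{Sp}(H^n)$.

By symplectic invariant theory, the Hodge classes on the powers of such an $X_s$ are generated by hyperplane classes and by the pullbacks of the middle K\"unneth component of the diagonal. That component is algebraic, because the other components are polynomials in hyperplane classes. So the Hodge conjecture holds for every power of $X_s$.
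\end{example}

\begin{example}[Isomorphic Hodge structures]
Let $X$ and $Y$ be smooth projective varieties over $k$, and let $i>0$. Suppose that $u\colon H^i(X(\C),\Q)\to H^i(Y(\C),\Q)$ is an isomorphism of Hodge structures, and that their endomorphism algebra is a totally real field. Apply Proposition~\ref{prop:noTate}(2) to their direct sum, viewed as a system on $X\times Y$. Since $u$ commutes with the Mumford--Tate group, it commutes with $G_\ell^0$. The two $\ell$-adic representations are therefore isomorphic over a finite extension of $k$.
\end{example}

\begin{thebibliography}{OAI26b}

\bibitem[And92]{And92} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem[And96]{And96} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. 305 (1996), 205--248.

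\bibitem[And04]{And04} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, Soc. Math. France, 2004.

\bibitem[BBU26]{BBU} G. Baldi, G. Binyamini and D. Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.

\bibitem[BO83]{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983), 159--199.

\bibitem[CT13]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. 162 (2013), 2301--2344.

\bibitem[CS14]{CS} F. Charles and C. Schnell, \emph{Notes on absolute Hodge classes}, in: Hodge theory, Math. Notes 49, Princeton Univ. Press, 2014.

\bibitem[Del74]{Del74} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem[Del82]{Del82} P. Deligne, \emph{Hodge cycles on abelian varieties}, in: Lecture Notes in Math. 900, Springer, 1982, 9--100.

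\bibitem[Fal88]{Fal} G. Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. 1 (1988), 255--299.

\bibitem[GM87]{GM} H. Gillet and W. Messing, \emph{Cycle classes and Riemann--Roch for crystalline cohomology}, Duke Math. J. 55 (1987), 501--538.

\bibitem[Isi26]{Ising} \emph{Odd Ising periods and their algebraic relations}, arXiv:2612.33855.

\bibitem[KW03]{KW} M. Kisin and S. Wortmann, \emph{A note on Artin motives}, Math. Res. Lett. 10 (2003), 375--389.

\bibitem[KOU23]{KOU} B. Klingler, A. Otwinowska and D. Urbanik, \emph{On the fields of definition of Hodge loci}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[Maz73]{Maz} B. Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. 98 (1973), 58--95.

\bibitem[Mom81]{Mom} F. Momose, \emph{On the $\ell$-adic representations attached to modular forms}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981), 89--109.

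\bibitem[Moo17]{Moo} B. Moonen, \emph{On the Tate and Mumford--Tate conjectures in codimension $1$ for varieties with $h^{2,0}=1$}, Duke Math. J. 166 (2017), 739--799.

\bibitem[OAI26a]{OAI} OpenAI, \emph{Monodromy and algebraic relations among periods}, preprint, 11 December 2026.

\bibitem[OAI26b]{OAIMT} OpenAI, \emph{The Mumford--Tate conjecture for abelian varieties}, preprint, 11 December 2026.

\bibitem[PS71]{PS} I. Piatetski-Shapiro, \emph{Interrelations between the Tate and Hodge conjectures for abelian varieties}, Mat. Sb. 85 (1971), 610--620.

\bibitem[Rib85]{Rib} K. Ribet, \emph{On $\ell$-adic representations attached to modular forms II}, Glasgow Math. J. 27 (1985), 185--194.

\bibitem[Sch90]{Sch} A. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990), 419--430.

\bibitem[Sen73]{Sen} S. Sen, \emph{Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. 97 (1973), 160--170.

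\bibitem[Ser89]{Ser} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[Voi07]{Voi} C. Voisin, \emph{Hodge loci and absolute Hodge classes}, Compos. Math. 143 (2007), 945--958.

\bibitem[Wan26]{Wang} Z. Wang, \emph{Conditional proof of the full-denominator Lang--Rohrlich conjecture via a Fermat period matrix}, arXiv:2612.21122.

\bibitem[W\"us89]{Wus} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989), 501--517.

\end{thebibliography}

\end{document}
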